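\documentclass[a4paper,conference]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\STS}{\mathrm{STS}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Polymer Expansions for Steiner Triple Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the number of Steiner triple systems on $n$ points up to a
factor $1+o(1)$. The count is turned into a loop series whose small loops
are summed by a convergent polymer expansion. The remainder is controlled
by a spectral inequality for polynomials in a symmetric matrix.
\end{abstract}

\section{Introduction}

The loop series of Chertkov and Chernyak \cite{CC} expands a partition
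function around a stationary point, so that all terms with a dangling edge
vanish. Macris and Vuffray \cite{MV} showed, for cycle codes, how to draw
rigorous estimates from it. They regard connected loops as polymers, sum the
small ones by a polymer expansion, and bound the large ones separately. Their
factor graph is random and their goal is the free energy per variable. Here
we apply this scheme to a deterministic counting problem, and obtain the
partition function itself.

A Steiner triple system is a partition of the edges of $K_n$ into triangles.
One exists exactly when $n\equiv1,3\pmod 6$ \cite{Kirkman}. Let $\STS(n)$ be
their number on $n$ labelled points. Wilson \cite{Wilson} conjectured that
$\STS(n)=((1+o(1))n/e^2)^{n^2/6}$. Linial and Luria \cite{LL} proved the
upper bound and Keevash \cite{Keevash} the lower bound. In quantitative form
\cite{Kwan} these methods leave an undetermined factor $\exp(O(n^{2-a}))$
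for a small $a>0$. To our knowledge not even the term of order $n\ln n$ in
$\ln\STS(n)$ was known. Asymptotic formulas are available for some related
objects: designs whose index grows as a large power of $n$ \cite{KLP}, Euler
tours of $K_n$ \cite{MR}, and Latin rectangles with $o(n)$ rows, which Li
\cite{Li} counts with a centred cluster expansion.

We prove that, \emph{as $n\to\infty$ with $n\equiv 1,3\pmod 6$,}
\begin{equation}
\STS(n)\sim\sqrt3\;2^{\frac{n-1}{2}}\,n^{\frac{n(n-1)}{6}}
\,e^{-\frac{n^2}{3}+\frac{5n}{12}+\frac{19}{72}} .
\label{main}
\end{equation}
The proof uses no existence theorem for designs. As a numerical check, the
numbers of isomorphism classes for $n=19$ \cite{KO} and $n=21$ \cite{HO},
multiplied by $n!$, are about $1.001$ and $1.002$ times the right-hand side.

In \cite{MV} large polymers are removed by averaging over the graph, which
is impossible here. The main new ingredient is a substitute for that step,
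Lemma \ref{spectral}. It shows that only matrices close to rank one
contribute to the generating polynomial. Its proof matches Young diagrams
with spectra, an idea familiar from Keyl and Werner \cite{KW}.

Throughout, $n\equiv1,3\pmod6$ is large and
\[
N=\tbinom n2,\quad M=\tfrac N3,\quad T=((n-2)!!)^n,\quad
J=\lceil n^{1.99}\rceil .
\]
The letters $C,c$ denote positive absolute constants that may change from
line to line. We write $\|X\|$ for the operator norm and $\|X\|_p$ for the
$\ell^p$ norm of the singular values. Weyl's inequality
\cite[Thm.~II.3.6]{Bhatia} states that the eigenvalues satisfy
$\sum_i|x_i|^3\le\|X\|_3^3$.

\section{Matrix, loop and polymer representations}\label{rep}

Let $X$ be a symmetric $n\times n$ matrix of indeterminates. For a
polynomial $F$ let $\Phi(F)$ be the coefficient of
$\Omega=\prod_{a<b}X_{ab}$. A symmetric polynomial in $n$ variables is
evaluated at a matrix through its eigenvalues, and is then a polynomial in
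the traces $p_\ell=\tr X^\ell$. Each triangle occurs six times in $p_3$, so
\begin{equation}
\Phi(p_3^M)=6^M M!\;\STS(n).
\label{count}
\end{equation}

Define $h_k$ by $\det(I-tX)^{-1/2}=\sum_k h_kt^k$. This series equals
$\E\exp(t\,g^{\top}Xg/2)$ for a standard Gaussian vector $g$. Hence, for a
simple graph with $k$ edges and even degrees $d_a$, the corresponding
monomial has coefficient $\prod_a(d_a-1)!!$ in $h_k$. (Gaussian formulas of
this type for circuit partitions appear in \cite{MoRu}.)

\subsection*{A random matrix}
If $|m_r|\le K^r$ for all $r\geq1$, then
$1+2\operatorname{Re}\sum_r m_r\zeta^{-r}$ is a probability density for
normalized arc length on $|\zeta|=3K$, and its moments are
$\E\zeta^r=m_r$. We use this twice.

First, let $Y$ be symmetric with zero diagonal, with independent and
identically distributed bounded complex entries above it, such that
$\E Y_{ab}=1$ and $\E Y_{ab}^r=0$ for $r\ge2$.

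Second, the variable $s=n/\chi_n^2$ satisfies
\begin{equation}
\E s^r=\frac{n^r}{(n-2)(n-4)\cdots(n-2r)},\quad r\le\frac{n-1}2 .
\label{smom}
\end{equation}
The last of these moments is at most $C^n$, and $\mathbb P[s>2]\ge c^n$. By
Lyapunov's inequality the same moments conditioned on $s>2$ are at most
$C^r$. On the event $s>2$ we replace $s$ by a bounded complex variable with
these conditional moments. Then \eqref{smom} still holds, $|s|\le C$, and
$s$ has changed only with probability at most $e^{-cn}$. Let $S$ be diagonal
with independent copies $s_1,\dots,s_n$, independent of $Y$, and put
$A=SY/n$.

For every homogeneous symmetric polynomial $q$ of degree $k\le N$,
\begin{equation}
\Phi(h_{N-k}\,q)=T\;\E\,q(A).
\label{moment}
\end{equation}
Indeed, expand $q$ into products of closed walks. On both sides a term
survives only if its steps form a simple graph. If this graph has degrees
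$2r_a$, both sides give it the weight $\prod_a(n-2-2r_a)!!$.

Write $Y=\one\one^{\top}+W$, where $\one$ is the all-ones vector. Then
$W_{aa}=-1$, and an entry $w$ off the diagonal satisfies
\begin{equation}
\E w=0,\quad \E w^2=-1,\quad \E w^3=2,\quad \E w^4=-3 .
\label{wmom}
\end{equation}
Put $\sigma_k=\frac1n\sum_as_a^k$ and $\sigma=\sigma_1$. Call $S$
\emph{typical} if $|\sigma-1|\le1/100$. Until Section \ref{sts} we fix a
typical $S$ and average over $W$ only. All bounds are uniform in $S$.

Let $\mathcal U$ be the set of $x\in\mathbb C^n$ with $|x_1-1|\le1/20$ and
$|x_i|\le1/20$ for $i\ge2$. On $\mathcal U$ define
$u(x)=\sum_{i\ge2}x_i^3/x_1^3$ and
\begin{equation}
Q(x)=(1+u(x))^M\prod_{i\ge2}(1-x_i)^{1/2}.
\label{Q}
\end{equation}
Section \ref{sts} reduces \eqref{count} to a truncated expectation of
$Q(A)$.

Regard $A$ as a function of an arbitrary complex symmetric $W$. At $W=0$ it
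is a matrix $A_0$ of rank one and bounded norm, with resolvent
$I/\zeta+A_0/(\zeta(\zeta-\sigma))$. Therefore, for $\|W\|\le cn$, the
suitably ordered spectrum $x$ of $A$ lies in $\mathcal U$, and $Q(A)$ is
analytic in $W$. Moreover
\begin{equation}
|u(x)|\le C\|W\|_3^3/n^3 .
\label{ubound}
\end{equation}
To see this, note that
$\frac1{2\pi i}\oint_{|\zeta|=1/2}\zeta(\zeta-A)^{-1}d\zeta$ has eigenvalues
$0,x_2,\dots,x_n$ and vanishes at $A_0$. Then apply the resolvent identity
and Weyl's inequality.

\subsection*{Loops and polymers}
Put $B=SW/n$, and for $\ell\ge1$ let
\[
\tau_\ell=\tr B^\ell,\qquad \pi_\ell=\tfrac1n\one^{\top}B^\ell S\one .
\]
Both have degree $\ell$ in $W$. For small $W$ and $|\zeta|\geq 1/2$,
\[
\det(\zeta-A)=\det(\zeta-B)\Bigl(1-\frac\sigma\zeta-
\sum_{\ell\ge1}\frac{\pi_\ell}{\zeta^{\ell+1}}\Bigr).
\]
Thus $x_1=\sigma+\sum_\ell\pi_\ell x_1^{-\ell}$. If $\psi$ is analytic in
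the unit disc and $\psi(0)=0$, the argument principle gives
\begin{align}
\sum_{i\ge2}\psi(x_i)&=\tr\psi(B)\nonumber\\
&-\oint_{|\zeta|=\frac12}\psi'(\zeta)
\ln\Bigl(1+\frac{\sum_\ell\pi_\ell\zeta^{-\ell}}{\sigma-\zeta}\Bigr)
\frac{d\zeta}{2\pi i}.
\label{arg}
\end{align}
We take $\psi=\zeta^3$ and $\psi=\frac12\ln(1-\zeta)$. This expresses
\[
V=\ln Q(A)=M\ln(1+u)+\tfrac12\sum_{i\ge2}\ln(1-x_i)
\]
as a power series in the $\tau_\ell$ and $\pi_\ell$. Treated as functions of
independent variables, $\ln(1+u)$ and the last sum are analytic and bounded
on the polydisc $|\tau_\ell|,|\pi_\ell|\le c^\ell$. By \eqref{arg}, $u$ has
no term of degree below three and contains no $\tau_\ell$ other than
$\tau_3$. By Cauchy's estimate, a monomial of degree $m$ in $W$ therefore
has coefficient at most $n^2C^m$ in $V$, and at most $C$ if $m\le2$. There
are at most $C^m$ such monomials. The variables $\tau_1,\tau_2$ occur only
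as linear terms.

The \emph{pattern} of a monomial is the graph with one cycle of length
$\ell$ for each factor $\tau_\ell$ and one path of length $\ell$ for each
factor $\pi_\ell$. We call its edges \emph{slots}, and we call the edges of
$K_n$ \emph{pairs}. A pattern with at least three slots is a simple graph of
maximum degree at most two. The monomial is the average, over all labellings
of the vertices of its pattern by $1,\dots,n$, of the product of one $s_a$
per vertex and one $W_{ab}$ per slot.

A \emph{tile} $\alpha$ is a labelled pattern, and its size $|\alpha|$ is its
number of slots. Thus $V=\sum_\alpha V_\alpha$. If $\alpha$ has $v$
vertices, then
\begin{equation}
|V_\alpha|\le
\begin{cases}C^{|\alpha|}n^{2-v},&|\alpha|\ge3,\\
Cn^{-v},&|\alpha|\le2.\end{cases}
\label{tile}
\end{equation}
A slot with labels $a\ne b$ \emph{covers} the pair $ab$.

Replace $W$ by $zW$ and define the formal series
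\[
Z(z)=\E\exp\Bigl(\sum_\alpha z^{|\alpha|}V_\alpha\Bigr)=\sum_mZ_mz^m .
\]
Tiles that cover no pair are not random. Let $V_0(z)$ be their sum. Each
component of such a tile carries a single label, so the $m$th coefficient of
$V_0$ is at most $C^mn^{2-2m/3}$.

Consider a multiset $\gamma$ of the remaining tiles, with multiplicities
$k_\alpha$. Its size $|\gamma|$ is its total number of slots, its support is
the set of covered pairs, and its activity is
\[
K(\gamma)=\E\prod_\alpha V_\alpha^{k_\alpha}/k_\alpha! .
\]
Since $\E w=0$, the activity vanishes if some pair is covered by exactly one
slot. Multisets without such a dangling pair are the \emph{loops} of our
model. A loop whose tiles are connected through common pairs is a
\emph{polymer}. Activities factor over disjoint supports, so
\begin{equation}
Z(z)=e^{V_0(z)}\sum_{\{\gamma_1,\dots,\gamma_k\}}
\prod_{i=1}^kK(\gamma_i)z^{|\gamma_i|},
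\label{gas}
\end{equation}
where the sum is over sets of polymers with disjoint supports.

\section{Polymer expansion}\label{exp}

Let $Z_p(z)$ be \eqref{gas} restricted to polymers of size at most $J$. It
agrees with $Z(z)$ up to order $z^J$. We use the criterion of Koteck\'y and
Preiss \cite{KP} in the following form. Suppose that, for every pair $e_0$,
\begin{equation}
\sum_{\gamma\ni e_0,\ |\gamma|\le J}|K(\gamma)|\,(e\,z_0)^{|\gamma|}\le1,
\label{KP}
\end{equation}
where $\gamma\ni e_0$ means that $\gamma$ covers $e_0$. Then on $|z|\le z_0$
the restricted polymer sum has an analytic logarithm of modulus at most $N$.

\begin{lemma}\label{loops}
Let $\epsilon=10^{-3}$. For every pair $e_0$ and every $m\le J$,
\[
\sum_{\gamma\ni e_0,\ |\gamma|=m}|K(\gamma)|\le(Cn^{-\epsilon/24})^m .
\]
\end{lemma}

\begin{IEEEproof}
Put $\Lambda=n^{1-\epsilon}$. Call a label \emph{heavy} if it lies in more
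than $\Lambda$ pairs of the support, and \emph{light} otherwise. The set $H$
of heavy labels has at most $2m/\Lambda$ elements. Hence $|H|\le\Lambda$,
$|H|^2\le mn^{-\epsilon}$, and there are at most $2^m$ choices for $H$. Fix
$H$.

\emph{Exploration.} Start a queue with $e_0$. For the pair at its head, list
in any order the $r\geq0$ tiles not yet listed that cover it, and append the
newly met pairs to the queue. In each of these tiles, the first slot
covering the head pair is the \emph{anchor}. The vertices outside the anchor
are \emph{free}. Summing over explorations instead of multisets replaces
$\prod1/k_\alpha!$ by $\prod1/r!$.

There are at most $C^m$ choices for the numbers $r$, the patterns, the
anchors and their orientations. Fix them. The labels of the free vertices
then determine the exploration. By \eqref{tile}, the sum over these labels
is at most $C^mn^{-2j_0}$ times an average over independent uniform labels,
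where $j_0$ is the number of tiles of size at most two.

Reveal the free labels one at a time, tile by tile. A free vertex is
\emph{rare} if its label
\begin{enumerate}
\item is heavy, or
\item equals that of an earlier vertex within distance two in the same
pattern, or
\item forms an already covered pair with the light label of an earlier
neighbour.
\end{enumerate}
As long as each light label lies in at most $\Lambda$ covered pairs, this
has conditional probability at most $(3\Lambda+4)/n\le4n^{-\epsilon}$.

Let $j_2$ be the number of tiles whose anchor has two heavy labels. At most
$mn^{-\epsilon}$ pairs have two heavy ends. Applying
$1/r!\le\exp(n^\epsilon)n^{-\epsilon r}$ to these pairs gives
$\prod1/r!\le e^mn^{-\epsilon j_2}$. There are at most $4^m$ choices for the
set of rare vertices. Thus the explorations with $R$ rare vertices and given
$j_0,j_2$ contribute at most $C^mn^{-\epsilon(R+j_0+j_2)}$. It remains to
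prove that every polymer satisfies
\begin{equation}
m/3\le8R+j_2+3j_0 .
\label{charge}
\end{equation}

\emph{Absence of dangling pairs.} Call a slot other than an anchor
\emph{exceptional} if its tile has size at most two, or if one of its ends
is rare or adjacent to a rare vertex. A rare vertex accounts for at most
four such slots. Call a slot \emph{fresh} if it is neither an anchor nor
exceptional, and both its labels are light.

By 2), a fresh slot covers a pair. By 3), this pair was not covered earlier.
By 2) again, and because anchor labels are distinct, it is not covered by
another slot completed at the same moment. So fresh slots cover distinct
pairs. Each of these pairs is covered again, necessarily by an exceptional
slot or by an anchor with two light labels. Therefore
\begin{equation}
\#\text{fresh}-\#\text{exceptional}-\#\text{light anchors}\le0 .
\label{balance}
\end{equation}
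Take a tile of size $k\ge3$ with $h\in\{0,1,2\}$ heavy anchor labels and $y$
exceptional slots. It has at least $k-1-h-y$ fresh slots. Its contribution
to the left side of \eqref{balance} is therefore at least
\[
k-2-\mathbb I(h=2)-2y\ge k/3-\mathbb I(h=2)-2y .
\]
A tile of size $k\le2$ contributes at least $-2\ge k/3-3$. Summing over the
tiles gives \eqref{charge}.
\end{IEEEproof}

Next we evaluate the terms of bounded order. Put $\rho=\sigma_2/\sigma^2$.

\begin{lemma}\label{low}
For fixed $m$, the coefficient of $z^m$ in $\ln Z(z)$ is
$na_m+b_m+O(1/n)$. Here $a_m,b_m$ are polynomials in $1/\sigma$ and the
$\sigma_k$ that do not depend on $n$. The only nonzero $a_m$ are
$a_3=\rho/2$ and $a_6=-\rho^3/12$. At $S=I$ only finitely many $b_m$ are
nonzero, and their sum is $-23/72$.
\end{lemma}

\begin{IEEEproof}
Group the labellings by their equalities. Each coefficient is then a Laurent
polynomial in $n$, whose coefficients are polynomials in $1/\sigma$ and
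the $\sigma_k$. All estimates below are for a fixed power of $z$. In each
formula only finitely many powers survive as $n\to\infty$, and we record
their sum.

We repeatedly use the following fact. A joint cumulant of monomials in the
entries of $W$ vanishes unless they are connected through common pairs and
no pair occurs exactly once.

\emph{Step 1: the leading interaction.} Let $U=M\tau_3/\sigma^3$. Up to a
bounded constant, $U$ is a sum of triangle items $w_{ab}w_{bc}w_{ca}$ and
pair items $w_{ab}^2$ with coefficients $O(1/n)$. At $S=I$, with
$\mu=(n-1)/n^2$,
\[
U=\mu\Bigl(\sum_{a<b<c}w_{ab}w_{bc}w_{ca}-\sum_{a<b}w_{ab}^2-\frac n6\Bigr).
\]
In $\ln\E e^U$, diagrams with $t$ triangle items, $r$ pair items and $v$
labels contribute $O(n^{v-t-r})$. We list those with $v\ge t+r$.

If $t=0$, then $v=2$ and $r\le2$. If $t\geq1$, the triangles are connected
through pairs, so the number $E$ of covered pairs is at least $2v-3$. Each
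of these pairs belongs to at least two items, so $2E\le3t+r$. It follows
that $3\le v\le6-2r$.

Suppose $E=2v-3$. Then the graph arises from a triangle by repeatedly
joining a new vertex to both ends of an edge. It has exactly $v-2$
triangles, and all of them occur. For $v=5,6$ our inequalities force
$E=2v-3$ and $r=0$. But at least three of the triangles then have a private
edge and must be repeated, so $t\ge v+1$, a contradiction. For $v=4$ and
$E=5$, both triangles have two private edges and must be repeated. For $v=4$
and $E=6$ we get the four faces of $K_4$. For $v=3$ we get
$(t,r)=(2,0),(3,0),(2,1)$.

By \eqref{wmom}, the contributions at $S=I$ are as follows, up to $O(1/n)$.
\begin{center}
\begin{tabular}{lc}
\hline
the constant in $U$ & $-1/6$\\
one pair item & $n/2-1$\\
one pair item twice & $-1$\\
one triangle twice & $-n/12+5/12$\\
one triangle three times & $2/9$\\
one triangle twice, with a pair item & $1$\\
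two adjacent triangles, each twice & $-1/4$\\
the four faces of $K_4$ & $1/24$\\
\hline
\end{tabular}
\end{center}
Here the third, sixth and seventh rows use $\E w^4-(\E w^2)^2=-4$. The total
is $5n/12-53/72$. For general $S$, the two terms of order $n$ acquire the
factors $\rho$ and $\rho^3$.

Define the formal expectation $\langle F\rangle=\E[Fe^U]/\E e^U$. The same
list, with one item marked, gives at $S=I$
\begin{align}
\langle\phi(w_{ab})\rangle&=\E\phi(w)-
\frac{\E[\phi(w)(w^2+1)]}{2n}+O(n^{-2}),\nonumber\\
\langle w_{ab}w_{bc}w_{ca}\rangle&=-1/n+O(n^{-2})
\label{tilt}
\end{align}
for each fixed polynomial $\phi$. It also gives
$\langle U\rangle=n/3+O(1)$. In particular
$\langle w_{ab}\rangle=-1/n+O(n^{-2})$.

\emph{Step 2: the other terms are bounded.} We have
$\ln Z=\ln\E e^U+\ln\langle e^{V-U}\rangle$. Rescale
\[
\hat\pi_\ell=n^{\lceil\ell/2\rceil}\pi_\ell,\qquad\hat\tau_3=n\tau_3 .
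\]
Every monomial of $M\ln(1+u)-U$ is either a product of at least two
variables or a $\pi_\ell$ with $\ell\ge3$. So $V-U$ has bounded coefficients
as a series in the $\hat\pi_\ell$, $\hat\tau_3$ and the other $\tau_\ell$.
The variable $\tau_1=-\sigma$ is not random.

A joint cumulant under $\langle\cdot\rangle$ is the sum over $j\geq0$ of
$1/j!$ times the ordinary cumulant with $j$ copies of $U$ inserted. Expand
all variables into walks. Consider a nonzero diagram with $v$ labels, and a
spanning tree of the graph it covers. Give a closed walk of length three
\emph{capacity} two, and any other walk capacity equal to its length. No
walk has more steps on the tree than its capacity, and each tree edge is
traversed at least twice. Hence
\[
d=(\text{total capacity})-2(v-1)\ge0 .
\]
More precisely, $d$ is at least the number of traversals of tree edges
beyond the second, plus the number of steps off the tree made by walks other
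than closed walks of length three.

The diagram contributes $O(n^{1-d/2-\omega})$, where $\omega$ is a sum of
costs. A copy of $U$ costs $0$, and $\hat\pi_\ell$ with $\ell$ odd costs
$1/2$. Each of $\tau_2$, $\hat\tau_3$ and $\hat\pi_\ell$ with $\ell$ even
costs $1$. A $\tau_\ell$ with $\ell\geq4$ costs $\ell/2$. For the mean of an
odd $\hat\pi_\ell$, the number $d$ is odd.

Thus all joint cumulants are $O(1)$. They tend to zero, except for means and
for covariances of two odd $\hat\pi_\ell$. The means of the $\tau_\ell$ with
$\ell\ge4$ also tend to zero. This proves the claim about $a_m$. It also
shows that in the limit $\langle e^{V-U}\rangle$ is computed by the Gaussian
rules.

\emph{Step 3: the constant.} Let $S=I$. Formula \eqref{arg} gives
\[
\sum_{i\ge2}x_i^3=\tau_3-3\pi_3-3\pi_4+3\pi_1\pi_2+3\pi_2^2+\cdots,
\]
and $x_1=1+\pi_1+\pi_2+\cdots$. Omitting terms whose rescaled coefficients
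are $O(1/n)$, and the $\tau_\ell$ with $\ell\ge4$, we obtain
\begin{align}
V-U={}&\tfrac12\bigl[-\hat\pi_3-\hat\pi_4+\hat\pi_1\hat\pi_2+\hat\pi_2^2
-\hat\tau_3(\hat\pi_1+\hat\pi_2)\bigr]\nonumber\\
&-\hat\tau_3^2/12-\tau_1/2-\tau_2/4 .
\label{VU}
\end{align}

The means of $\tau_2,\hat\pi_2,\hat\pi_4$ and the covariances of
$\hat\pi_1,\hat\pi_3$ come from diagrams with $d=0$. Since the spanning tree
is arbitrary, every step of these variables is then a bridge traversed
exactly twice. A closed walk of length three that uses a bridge uses it
twice, so no copy of $U$ can be attached. Counting doubled trees, and using
Step 1 for $\hat\tau_3$, we find the limits
\begin{gather*}
\tau_1=\tau_2=\hat\pi_2=-1,\qquad\hat\pi_4=\hat\tau_3=2,\\
\operatorname{Var}\hat\pi_1=-2,\quad
\operatorname{Cov}(\hat\pi_1,\hat\pi_3)=4,\quad
\operatorname{Var}\hat\pi_3=-10 .
\end{gather*}
These are formal covariances, without complex conjugation. For the last two,
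note that a walk of length three on a tree, using no edge three times, is a
path or repeats an edge in one of two ways.

By \eqref{tilt}, $\langle\hat\pi_1\rangle\to-2$. For
$\hat\pi_3=n^{-2}\one^{\top}W^3\one$ write $W=W^\circ-I$. The terms
containing $I$ contribute $3$. The walks of $(W^\circ)^3$ are of four kinds.
\begin{itemize}
\item One pair traversed three times contributes $\E w^3=2$.
\item Triangles contribute $-1$, by \eqref{tilt}.
\item The terms $w_{ab}^2w_{ac}$ with $a,b,c$ distinct occur twice each.
Multiples of $Y_{ab}^2$ have mean zero, so $w_{ab}^2$ may be replaced by
$-1-2w_{ab}$. The sum of the terms $w_{ab}w_{ac}$ has no diagram with $d=0$,
so its mean is $O(n)$. By \eqref{tilt} the contribution is $2$.
\item For a path with four distinct labels, each end edge is traversed at
least three times or lies in a triangle, and no triangle contains both.
Choose the spanning tree to avoid the end edges that lie in triangles. This
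shows $d\ge2$, so the contribution is $0$.
\end{itemize}
Hence $\langle\hat\pi_3\rangle\to6$.

Now \eqref{VU} reduces to $\frac{11}{12}-\frac12(\hat\pi_3+3\hat\pi_1)$. The
bracket has mean $0$ and variance $-10+24-18=-4$. Therefore
$\ln\langle e^{V-U}\rangle\to\frac{11}{12}-\frac12=\frac5{12}$. Finally
$-\frac{53}{72}+\frac5{12}=-\frac{23}{72}$.
\end{IEEEproof}

\begin{proposition}\label{small}
There is a fixed polynomial $\beta$ in $1/\sigma$ and finitely many
$\sigma_k$, equal to $-23/72$ when all $\sigma_k=1$, such that for typical
$S$
\[
\sum_{m\le J}Z_m=\exp\Bigl(n\Bigl(\frac\rho2-\frac{\rho^3}{12}\Bigr)
+\beta+O\Bigl(\frac1n\Bigr)\Bigr).
\]
\end{proposition}

\begin{IEEEproof}
By Lemma \ref{loops}, \eqref{KP} holds with $z_0=n^{\epsilon/48}$. Together
with the bound on $V_0$, this shows that $\ln Z_p$ is analytic and $O(n^2)$
on $|z|\le z_0$. Its $m$th coefficient is therefore $O(n^2z_0^{-m})$. For a
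large constant $m_0$, the terms with $m>m_0$ sum to $O(1/n)$ on $|z|\le2$.

Lemma \ref{low} evaluates the other terms. It gives the stated expression
for $Z_p(1)$, with $\beta=\sum_{m\le m_0}b_m$, and it gives
$|\ln Z_p|=O(n)$ on $|z|\le2$. By Cauchy's estimate,
$\sum_{m\le J}Z_m=Z_p(1)+O(e^{Cn}2^{-J})$. The error is negligible because
$|Z_p(1)|\geq e^{-Cn}$.
\end{IEEEproof}

\section{Counting Steiner triple systems}\label{sts}

\begin{proposition}\label{result}
As $n\to\infty$ with $n\equiv1,3\pmod6$,
\[
\STS(n)=(1+o(1))\,\frac{T\sqrt{\pi N}}{6^MM!}\,
\exp\Bigl(\frac{5n}{12}+\frac{13}{72}\Bigr).
\]
\end{proposition}

Stirling's formula gives $T\sim2^{n/2}n^Ne^{-n^2/2+1/6}$ and
\[
6^MM!\sim\sqrt{2\pi M}\,n^{2M}e^{-n^2/6+1/12}.
\]
So the proposition is equivalent to \eqref{main}.

For the proof we approximate $Q$ by a symmetric polynomial of degree $o(N)$,
to which \eqref{moment} applies. Let $D=\lceil n^{1.995}\rceil$ and
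\begin{align*}
b(u)&=\sum_{j\le J}\binom Mju^j,\\
\varphi(t)&=\sum_{i=D}^{2D-1}\binom{2D-1}{i}t^i(1-t)^{2D-1-i}.
\end{align*}
Let $r(y)$ be the Taylor polynomial of $\prod_{i=1}^{n-1}(1-y_i)^{1/2}$ of
total degree $D$. Writing $x^{(i)}$ for $x$ without its $i$th coordinate,
set
\[
q(x)=\sum_{i=1}^n\varphi(x_i)\,r(x^{(i)})\,
b\Bigl(\sum_{k\ne i}x_k^3/x_i^3\Bigr).
\]
Since $t^D$ divides $\varphi$ and $D\ge3J$, this is a symmetric polynomial
of degree at most $3D$.

We record four elementary facts. First, $\varphi(t)+\varphi(1-t)=1$. Second,
$|\varphi(t)t^{-3j}|\le4^{-D}20^{3J}$ for $|t|\le1/20$ and $0\le j\le J$.
Third, the Taylor coefficients of $\prod(1-y_i)^{1/2}$ have absolute sum at
most $2^n$. Fourth, $J\ln n=o(D)$. It follows that
\begin{align}
|q(x)|&\le e^{O(D)}&&\text{if }\max_i|x_i|=O(1),\label{qbig}\\
q(x)&=Q_J(x)+O(e^{-D})&&\text{if }x\in\mathcal U,\label{qloc}
\end{align}
where $Q_J$ is \eqref{Q} with $(1+u)^M$ replaced by $b(u)$. In \eqref{qloc},
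each term with $i\geq2$ is at most $(1.05/4)^De^{o(D)}$.

Let $c_N=\binom{2N}N4^{-N}=[t^N](1-t)^{-1/2}$, and define the homogeneous
symmetric polynomial
\[
G(x)=c_N^{-1}\,[t^N]\;q(tx)\prod_{i=1}^n(1-tx_i)^{-1/2}.
\]
By \eqref{count} and \eqref{moment},
\begin{equation}
6^MM!\;\STS(n)=c_N^{-1}\,T\,\E q(A)+\Phi(p_3^M-G).
\label{split}
\end{equation}
This identity plays the role of the split into small and large polymers in
\cite{MV}. Two lemmas bound the last term, and a third links the first term
to Section \ref{exp}.

\begin{lemma}\label{spectral}
Every homogeneous polynomial $F$ of degree $N$ on complex symmetric
$n\times n$ matrices satisfies
\[
|\Phi(F)|\le T\,e^{2n^{1.98}}\max_{\|X\|_3=1}\|X\|^{N/4}|F(X)| .
\]
\end{lemma}

\begin{IEEEproof}
Let $\Gamma$ have independent standard complex Gaussian entries, and put
$\Xi=(\Gamma+\Gamma^{\top})/2$. Use the inner product
$(F,F')=\E F(\Xi)\overline{F'(\Xi)}$ and its norm. It is invariant under
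$X\mapsto OXO^{\top}$ for unitary $O$. Monomials are orthogonal, and
$\Phi(F)=2^N(F,\Omega)$.

We use a classical decomposition \cite[Thm.~5.7.3]{GW}. The polynomials of
degree $N$ are the direct sum of pairwise inequivalent irreducible subspaces
$\mathcal P_\lambda$, indexed by the partitions $\lambda$ of $N$ into at
most $n$ parts. Up to duality, $\mathcal P_\lambda$ has highest weight
$2\lambda$. It contains
$\Delta_\lambda=\prod_i\Delta_i^{\lambda_i-\lambda_{i+1}}$, where $\Delta_i$
is the leading principal minor of order $i$.

Put $d(m)=\binom{m+n-1}m$. The representation of highest weight $2\lambda$
embeds in $\bigotimes_a\mathrm{Sym}^{2\lambda_a}\mathbb C^n$, so
\[
\dim\mathcal P_\lambda\le\prod_ad(2\lambda_a)\le\prod_ad(\lambda_a)^2 .
\]
The antisymmetric part of $\Gamma$ is independent of $\Xi$ and circularly
symmetric. Hence
$\Delta_\lambda(\Xi)=\E[\Delta_\lambda(\Gamma)\mid\Xi]$. Jensen's
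inequality, and Hadamard's inequality for the rows $\Gamma_a$, give
\[
\|\Delta_\lambda\|^2\le\prod_a\E|\Gamma_a|^{2\lambda_a}
=\prod_a\lambda_a!\,d(\lambda_a).
\]

Let $X_y=\operatorname{diag}(y)$, where $y_a>0$ whenever $\lambda_a>0$.
Evaluation at $X_y$ is a functional on $\mathcal P_\lambda$ of norm at least
$\prod_ay_a^{\lambda_a}/\|\Delta_\lambda\|$. By Schur orthogonality, the
component $F_\lambda$ of $F$ satisfies, for Haar distributed $O$,
\[
\E_O|F(OX_yO^{\top})|^2\ge
\frac{\|F_\lambda\|^2\prod_ay_a^{2\lambda_a}}
{\|\Delta_\lambda\|^2\dim\mathcal P_\lambda}.
\]
Consequently
\begin{equation}
\|F_\lambda\|\le\max_O|F(OX_yO^{\top})|
\prod_a\frac{d(\lambda_a)^{3/2}\sqrt{\lambda_a!}}{y_a^{\lambda_a}} .
\label{comp}
\end{equation}

We apply \eqref{comp} twice. For $\Omega$ take $y_a=\lambda_a^{1/2}$. Then
$X=OX_yO^{\top}$ satisfies $\sum_{a<b}|X_{ab}|^2\le N/2$, so
$|\Omega(X)|\le2^{-N/2}$ by the inequality of arithmetic and geometric
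means. For $F$ take $y_a=(\lambda_a/N)^{1/3}$. Then $\|X\|_3=1$ and
$\|X\|^3=\lambda_1/N$. Let $F_\lambda^*$ be the maximum in \eqref{comp} for
this choice.

We have $\lambda_a!\le2n(\lambda_a/e)^{\lambda_a}$ and
$(2N)^{N/2}e^{-N}\le C^nT$. Hence
\[
2^N|(F_\lambda,\Omega_\lambda)|\le(Cn)^n\,T\,F_\lambda^*
\prod_ad(\lambda_a)^3\Bigl(\frac{\lambda_a}N\Bigr)^{\lambda_a/6}.
\]
Split the last power into two equal parts. The first part satisfies
\[
\prod_a(\lambda_a/N)^{\lambda_a/12}\le(\lambda_1/N)^{N/12}=\|X\|^{N/4}.
\]
The second part absorbs the dimensions. To see this, put
\[
\theta(m)=3\ln d(m)-\frac m{12}\ln\frac Nm .
\]
For $m\le n^{0.975}$, the bound $d(m)\le n^m$ gives $\theta(m)\le n^{0.98}$.
For $n^{0.975}\le m\le n^{1.01}$, the bound $d(m)\le(e(1+n/m))^m$ gives
$\theta(m)\le0$, because $3\cdot0.025<0.99/12$. For $n^{1.01}\le m\le N/2$,
the bound $d(m)\le n^{2n}$ gives $\theta(m)\le0$. At most one part exceeds
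$N/2$, and for it $\theta\le6n\ln n$.

Thus $\sum_a\theta(\lambda_a)\le n^{1.98}+6n\ln n$. Summing over the at most
$(N+1)^n$ partitions proves the lemma.
\end{IEEEproof}

\begin{lemma}\label{large}
$|\Phi(p_3^M-G)|\le T\exp(-n^{1.98})$.
\end{lemma}

\begin{IEEEproof}
If $\max|x_i|\le1$, then $|h_k(x)|\le(k+1)^n$. By \eqref{qbig} and
homogeneity, for all $x$,
\begin{equation}
|G(x)|\le e^{O(D)}\max_i|x_i|^N .
\label{Gbig}
\end{equation}

Now let $x_1=1$ and $|x_i|\le1/21$ for $i\ge2$. The function
\[
\eta(t)=q(tx)\prod_{i\ge2}(1-tx_i)^{-1/2}-b(u(x))
\]
is analytic and at most $e^{O(D)}$ on $|t|\le21/20$. For $1\le t\le21/20$ we
have $tx\in\mathcal U$ and $u(tx)=u(x)$. There \eqref{qloc} gives
$\eta(t)=O(2^ne^{-D})$. Compute $[t^N](1-t)^{-1/2}\eta(t)$ by integrating
over the circle $|t|=21/20$ and both sides of the cut $[1,21/20]$. The
circle contributes $O(e^{-cN})$. By homogeneity we conclude that
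\begin{equation}
G(x)=x_1^N\bigl(b(u(x))+O(e^{-D/2})\bigr)
\label{Gloc}
\end{equation}
whenever $x_1\neq0$ and $|x_i|\le|x_1|/21$ for all $i\ge2$.

Let $\|X\|_3=1$, and order its eigenvalues by decreasing modulus. Put
\[
a=|x_1|^3,\qquad v=\sum_{i\ge2}|x_i|^3,\qquad\delta=1-\|X\|^3 .
\]
Weyl's inequality gives $a+v\le1$. Applied to the exterior square of $X$, it
also gives
\begin{equation}
\tfrac12(a+v)v\le\sum_{i<j}|x_ix_j|^3\le\delta .
\label{wedge}
\end{equation}
Write $F=p_3^M-G$. If $a\le1-10^{-4}$ we use \eqref{Gbig}. Otherwise
\eqref{Gloc} applies, with $|b(u)|\le(1+v/a)^M$. In both cases
\[
|F(X)|\le2(a+v)^M+O(e^{-D/2}).
\]

Put $\delta_0=J/(100M)$. If $\delta\ge\delta_0$ or $a+v\le1/2$, it follows
that $\|X\|^{N/4}|F(X)|=O(e^{-J/400})$. In the remaining case \eqref{wedge}
gives $v\le4\delta_0$. Then $a\ge1/3$ and $|u|\le v/a\le12\delta_0=o(1)$.
Since $p_3^M=x_1^N(1+u)^M$, formula \eqref{Gloc} gives
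\[
|F(X)|\le\sum_{j>J}\Bigl(\frac{12eM\delta_0}j\Bigr)^j+O(e^{-D/2})
=O(3^{-J}).
\]
Lemma \ref{spectral} completes the proof.
\end{IEEEproof}

\begin{lemma}\label{trunc}
For typical $S$,
\[
\E[q(A)\mid S]=\sum_{m\le J}Z_m+O(e^{-J}).
\]
\end{lemma}

\begin{IEEEproof}
The norm $\|W\|_3$ is a convex, $O(1)$-Lipschitz function of independent
bounded entries. By Talagrand's inequality \cite[Thm.~2.1.13]{Tao}, its
deviation from the mean exceeds $t$ with probability at most $Ce^{-ct^2}$.
The mean is at most $n^{1/12}(\E\|W\|_4^4)^{1/4}=O(n^{5/6})$. Hence
\begin{equation}
\E\|W\|_3^m\le\bigl(C(n^{5/6}+\sqrt m)\bigr)^m .
\label{norms}
\end{equation}

Let $f_m$ and $g_m$ be the parts of degree $m$ in $W$ of $q(A)$ and
$Q_J(A)$. Only $m\le3D$ occurs in $q(A)$. By \eqref{qloc} and Cauchy's
estimate on the ball $\|W\|\le cn$,
\[
|f_m-g_m|\le Ce^{-D}(\|W\|/cn)^m .
\]
By \eqref{norms}, $\sum_{m\le3D}\E|f_m-g_m|=O(De^{-D})$.

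Since $u$ vanishes at $W=0$, the functions $Q_J(A)$ and $Q(A)$ agree up to
order $J$. So $\E g_m=Z_m$ for $m\le J$. For $J<m\le3D$, use the ball
$\|W\|_3\le(nm)^{1/3}$, whose radius is $o(n)$. On it \eqref{ubound} gives
$|Q_J|\le2^ne^{M|u|}\le C^m$. Cauchy's estimate and \eqref{norms} give
\[
\E|g_m|\le\Bigl(\frac{C\sqrt m}{(nm)^{1/3}}\Bigr)^m
=\bigl(C(m/n^2)^{1/6}\bigr)^m\le e^{-m}.
\]
Summing over $m$ proves the lemma.
\end{IEEEproof}

It remains to average over $S$.

\begin{IEEEproof}[Proof of Proposition \ref{result}]
Each event $|s_a-1|>1/200$ has probability at most $e^{-cn}$. As the $s_a$
are bounded, at least $cn$ of these events occur when $S$ is not typical.
This has probability at most $e^{-cn^2}$. Since $\|A\|=O(1)$, \eqref{qbig}
shows that such $S$ contribute $O(e^{-cn^2})$ to $\E q(A)$.

For typical $S$ we use Lemma \ref{trunc} and Proposition \ref{small}. We
have
\[
n(\rho-1)=\sigma^{-2}\Bigl(\sum_a(s_a-1)^2-n(\sigma-1)^2\Bigr).
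\]
By the moments of $n/\chi_n^2$, this tends to $2$ in probability, and each
$\sigma_k$ tends to $1$. The function $\rho/2-\rho^3/12$ has value $5/12$
and derivative $1/4$ at $\rho=1$. Hence, in probability,
\begin{equation}
e^{-5n/12}\,\E[q(A)\mid S]\to
\exp\Bigl(\frac12-\frac{23}{72}\Bigr)=e^{13/72}.
\label{limit}
\end{equation}

For typical $S$ the left side has modulus at most
$C\exp(C\sum_a|s_a-1|^2)$. The $s_a$ are bounded and independent, and
$\E|s_a-1|^2=O(1/n)$. So this majorant has a bounded second moment, and we
may take expectations in \eqref{limit}. This gives
\[
\E q(A)=(1+o(1))\,e^{5n/12+13/72}.
\]
Insert this in \eqref{split}, and use Lemma \ref{large} and
$c_N^{-1}\sim\sqrt{\pi N}$.
\end{IEEEproof}

\section{Conclusion}

Separating small from large loops gives the asymptotic number of Steiner
triple systems, including the constant factor. Lemma \ref{spectral} holds
for every homogeneous polynomial of degree $N$, and it may be useful for
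other decompositions of $K_n$ into short cycles. The rest of the argument
uses the fact that triangles are generated by a trace. Steiner systems with
larger blocks lack this structure, and we have not treated them.

\end{document}
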